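\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{Rema}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Bc}{B_{2,1}^{\frac d2+1}}
\newcommand{\BP}{B_{2,1}^{\frac d2+1,\Psi}}
\newcommand{\Bo}{B_{1,1}^{d+1}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[About the Beale--Kato--Majda criterion]{Failure of the Beale--Kato--Majda criterion for the Euler system in the critical space $B_{2,1}^{d/2+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

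\begin{abstract}
We prove that the Beale--Kato--Majda criterion is false for the incompressible Euler system in the critical Besov space $B_{2,1}^{d/2+1}(\RR^d)$, in every dimension $d\ge3$. We construct a solution which ceases to be Lipschitz in finite time while its vorticity remains continuous and arbitrarily small. The initial datum lies in $B^{d+1}_{1,1}$, the smallest critical Besov space. The vorticity is split into many weak layers, each of which evolves linearly. There are two main difficulties. The layers must be strong in the $\ell^1$ sense and weak in the $\ell^\infty$ sense, and the strain generated by a stretched layer is orthogonal to the direction of stretching. We overcome the second one by exchanging the roles of the coordinate axes infinitely many times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the continuation of strong solutions to the Euler system for a homogeneous incompressible fluid filling $\RR^d$,
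\begin{equation}\label{E}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u+\nabla p=0\\
\dv u=0\\
u_{|t=0}=u_0.
\end{array}\right.
\end{equation}
Here $u$ is the velocity and $p$ the pressure. The vorticity is the matrix $\omega=\nabla u-{}^t\nabla u$, which is identified with $\operatorname{curl}u$ when $d=3$. The system is locally well-posed in $H^s$ for $s>\frac d2+1$, and Beale, Kato and Majda \cite{BKM} proved that the lifespan $T^*$ of such a solution satisfies
\begin{equation}\label{bkm}
T^*<+\infty\quad\Longrightarrow\quad\int_0^{T^*}\|\omega(t)\|_{L^\infty}dt=+\infty.
\end{equation}
For these sub-critical regularities one can even replace $L^\infty$ by $\dot B^0_{\infty,\infty}$, see \cite{KOT}.

The local theory extends to the critical spaces $B_{p,1}^{1+d/p}$, by the works of Vishik \cite{V}, Chae \cite{Chae} and Pak and Park \cite{PP}. In this setting the known criterion involves the stronger norm $\|\omega\|_{L^1_TB^0_{\infty,1}}$. The validity of \eqref{bkm} is pointed out as unknown by Abidi, Hmidi and Keraani \cite{AHK} and, for the space $\Bc$, by Hmidi and Sulaiman \cite{HS}. It has been possible to do without it when the vorticity has a special structure. Vishik \cite{V} obtained global existence for $d=2$ from a linear growth estimate in $B^0_{\infty,1}$. Global existence in $B^{1+3/p}_{p,1}(\RR^3)$, $p<3$, was proved in \cite{AHK} for all axisymmetric data without swirl. For the slightly compressible plane flows treated in \cite{HS}, the lifespan goes to infinity in the incompressible limit.

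Finite time singularities are now known for \eqref{E} in dimension three. Elgindi \cite{El} and later C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} constructed them from $C^{1,\alpha}$ data with small $\alpha$, and the range $\alpha<\frac13$ was reached in \cite{Sh,Chen,BC2}. Blow up from smooth data was obtained recently in \cite{OAI}, see also \cite{ABC,Z}. All these solutions belong to classes where \eqref{bkm} holds, so their vorticity is unbounded. In another direction, regularity can be lost instantaneously in borderline spaces which have no local theory, see \cite{BL,EJ,EM,KJ,BC1}. Neither type of result decides whether \eqref{bkm} holds in $\Bc$. We show that it does not.

\begin{thm}\label{th1}
Let $d\geq3$ and $\eta>0$. There exists a divergence-free vector field $u_0\in\Bo(\RR^d)\subset\Bc(\RR^d)$, whose vorticity is compactly supported and smooth outside the origin, such that the maximal solution $u\in\mathcal C([0,T^*[;\Bc)$ of \eqref{E} satisfies
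$$
T^*\le1,\qquad\int_0^{T^*}\|\nabla u(t)\|_{L^\infty}dt=+\infty\qquad\textnormal{and}\qquad\sup_{0\le t<T^*}\|\omega(t)\|_{L^\infty}\le\eta.
$$
Moreover, $u$ extends to a weak solution in $\mathcal C([0,2];L^2)$ whose vorticity is continuous and bounded by $\eta$ on $[0,2]\times\RR^d$.
\end{thm}

\begin{Rema}
\begin{enumerate}
\item Together with \cite{V}, this shows that \eqref{bkm} holds in $\Bc$ if and only if $d=2$.
\item The datum belongs to all the spaces $B^{1+d/p}_{p,1}$. By the local theory recalled in Section \ref{s2}, it generates the same solution, with the same lifespan, for every $1<p<\infty$. In view of \cite{AHK}, no example in $B^{5/2}_{2,1}(\RR^3)$ can be axisymmetric without swirl.
\item Every element of $\Bc$ has some additional decay in frequency, measured by a profile $\Psi$. We shall see in Theorem \ref{th4} that \eqref{bkm} is true when $\Psi$ grows fast enough, for instance like $e^{q/\log q}$. We do not determine the exact threshold.
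\end{enumerate}
\end{Rema}

Let us describe the proof. We take two ideas from \cite{HS}. The first one, which goes back to \cite{V,HK}, is to split the vorticity into pieces living at different scales, to let each piece solve a linear equation, and to sum the pieces in $\ell^1$. It is used there to bound the Lipschitz norm, and we use it to make this norm large. The second one, introduced in \cite{H}, is to interpolate between a weak norm and a norm with a profile $\Psi$. It will transfer the growth from a sequence of smooth solutions to their limit.

The first difficulty is to keep the vorticity small. Our pieces are layers nested around a stagnation point, and each of them feels only the linear strain created by the outer ones. Such configurations, and their reduction to differential equations, appear in \cite{BL,EJ,KJ,CMZ,BC1,BC2}, and a continuous analogue is the fundamental model of \cite{El}. We use a very large number of very weak layers. Their strains add up at the origin and so do their Besov norms, but their vorticities have disjoint supports. In the limit, the logarithms $\ell=(\ell_1,\dots,\ell_d)$ of the stretching factors at the origin obey an equation
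$$
\partial_\sigma\partial_t\ell=\cF(\ell),
$$
where $\sigma$ measures the Besov norm that has been spent. We have to make $\ell$ infinite with a finite amount of $\sigma$.

The second difficulty is geometric. If the flow stretches the first axis and compresses the second and third ones equally, a layer becomes a bundle of vortex tubes and its strain is multiplied by $e^{\ell_1}$. But this strain acts in the plane orthogonal to the tubes, so it does not increase $\ell_1$. We therefore work with flows which form tubes along one axis at some time, and along a second axis at a later time. At an exponentially small cost we turn such a flow into one which forms longer tubes along the third axis and then along the first one. This step can be repeated indefinitely, and it is the main new ingredient of the paper.

Section \ref{s2} recalls some facts on Besov spaces. In Section \ref{s3} we derive the equation for the layers and compute $\cF$. Section \ref{s4} contains the amplification step. In Section \ref{s5} we state a more precise version of Theorem \ref{th1} and complete the proofs.

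\section{Basic Tools}\label{s2}

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ when $A\lesssim B\lesssim A$. The canonical basis of $\RR^d$ is $(e_1,\dots,e_d)$ and $\PP=\mathrm{Id}-\nabla\Delta^{-1}\dv$ is Leray's projector.

\subsection{Besov spaces}
Let $(\Delta_q)_{q\ge-1}$ be the usual Littlewood--Paley operators, see \cite{BCD}. The norm of $B^s_{p,1}$ is $\sum_q2^{qs}\|\Delta_qf\|_{L^p}$, and Bernstein inequalities give $\Bo\hookrightarrow B^{1+d/p}_{p,1}\hookrightarrow W^{1,\infty}$. Since $\Bo=L^1\cap\dot B^{d+1}_{1,1}$, we have
\begin{equation}\label{scal}
\|\kappa f(\cdot/\kappa)\|_{\Bo}\lesssim\|f\|_{\Bo},\qquad0<\kappa\le1.
\end{equation}
The operators $\Delta_q\PP$, $q\geq0$, are uniformly bounded on $L^1$, and the kernel of $\Delta_{-1}\PP$ has an integrable gradient. Hence, if $\int U=0$,
\begin{equation}\label{leray}
\|\PP U\|_{\Bo}\lesssim\|U\|_{W^{d+2,1}}+\big\||y|U\big\|_{L^1}.
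\end{equation}

Following \cite{H,HS}, we call \emph{profile} a nondecreasing function $\Psi:\{-1\}\cup\NN\to\,]0,+\infty[$ which tends to infinity and satisfies $\sup_q\Psi(q+1)/\Psi(q)<+\infty$. We set
$$
\|f\|_{B^{s,\Psi}_{2,1}}=\sum_{q\ge-1}\Psi(q)2^{qs}\|\Delta_qf\|_{L^2}.
$$
The next lemma is taken from \cite{H}, see also \cite[Corollary 1]{HS}.

\begin{lem}\label{prof}
If $\sum_q2^{qs}\sup_n\|\Delta_qf_n\|_{L^2}<+\infty$, then $(f_n)$ is bounded in $B^{s,\Psi}_{2,1}$ for some profile $\Psi$.
\end{lem}
Indeed, one chooses $q_1<q_2<\cdots$ such that the tail of the series from $q_k$ on is less than $2^{-k}$, and one takes $\Psi(q)=1+\#\{k:q_k\le q\}$.

\subsection{Local theory and energy estimates}
We use the following result, see \cite{Chae} and \cite[Chapter 7]{BCD}. Let $X=B^{1+d/p}_{p,1}$ with $1<p<\infty$, or $X=H^m$ with $m>\frac d2+1$. Every divergence-free $u_0\in X$ generates a unique maximal solution $u\in\mathcal C([0,T^*[;X)$ of \eqref{E}. If $T^*$ is finite, then
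$$
V(t):=\int_0^t\|\nabla u(\tau)\|_{L^\infty}d\tau\longrightarrow+\infty\quad\textnormal{as }t\to T^*.
$$
Profiles are propagated as in \cite[Proposition 1]{HS}.

\begin{lem}\label{ener}
Let $\Psi$ be a profile and $u\in\mathcal C([0,T];\Bc)$ a solution of \eqref{E}. There is a constant $C=C(d,\Psi)>0$ such that $\|u(t)\|_{\BP}\le\|u_0\|_{\BP}\,e^{CV(t)}$.
\end{lem}
\begin{proof}
The $L^2$ estimate for $\Delta_qu$ and the classical bound for $[\Delta_q,u\cdot\nabla]u$ coming from Bony's decomposition \cite[Chapter 2]{BCD} give, for a fixed integer $N_0$,
$$
\|\Delta_qu(t)\|_{L^2}\le\|\Delta_qu_0\|_{L^2}+C\int_0^t\|\nabla u\|_{L^\infty}\sum_{j\ge q-N_0}2^{q-j}\|\Delta_ju\|_{L^2}\,d\tau.
$$
We multiply by $\min(\Psi(q),M)2^{q(\frac d2+1)}$, sum over $q$, apply Gronwall's lemma and let $M\to+\infty$.
\end{proof}

\section{Preliminaries}\label{s3}

From now on $d\ge3$. In this section we study the effect, on the strain at the origin, of adding small vortex layers to a smooth solution.

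\subsection{Symmetric flows}
A vector field $U$ is \emph{symmetric} if $U(Rx)=RU(x)$ for all diagonal matrices $R$ with entries $\pm1$. Let $\cE$ be the set of symmetric solutions of \eqref{E} which belong to $\mathcal C([0,2];H^m)$ for all $m$ and whose initial vorticity is compactly supported. We set
$$
\ga=\Big\{z\in\RR^d:\ \sum z_m=0\Big\},\qquad\cH=\big\{\ell\in\mathcal C^1([0,2];\ga):\ \ell(0)=0\big\}.
$$
On $\ga$ we use the maximum norm, and on $\cH$ the norm $\|\ell\|=\sup_t|\dot\ell(t)|$. For $z\in\ga$, $e^z$ denotes the diagonal matrix with entries $e^{z_m}$.

If $u\in\cE$, then $u(t,0)=0$ and $\nabla u(t,0)$ is diagonal and traceless. We define the \emph{history} $\ell=\ell[u]\in\cH$ by
$$
\dot\ell_m(t)=\partial_mu_m(t,0).
$$
We say that $u'\in\cE$ is \emph{$\mu$-close} to $u$ if $\omega'(0)=\omega(0)$ outside the ball $B(0,\mu)$ and
$$
\|u'-u\|_{L^\infty([0,2];L^2)}+\|\omega'-\omega\|_{L^\infty([0,2]\times\RR^d)}\le\mu.
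$$

A \emph{seed} is a symmetric field $U\in\mathcal C_c^\infty(\RR^d\setminus\{0\})$, not necessarily divergence-free. It is odd, so $\int U=0$. For $z\in\ga$ we put
$$
U_z(y)=e^{-z}U(e^{-z}y),\qquad w_z=\PP U_z,\qquad\cF_U(z)=\big(\partial_m(w_z)_m(0)\big)_{1\le m\le d}\in\ga.
$$
The field $w_z$ has the same vorticity as $U_z$, and locally uniformly in $z$,
\begin{equation}\label{decay}
|\nabla^nw_z(y)|\le C_n(1+|y|)^{-d-n}.
\end{equation}
Let $\Gamma$ be the fundamental solution of the Laplacian. Since $U_z$ vanishes near the origin,
\begin{equation}\label{FU}
\cF_U(z)_m=\int_{\RR^d}U_z\cdot\nabla\partial_m^2\Gamma\,dx.
\end{equation}
In particular $\cF_U$ is smooth in $z$ and linear in $U$.

Let $\ell\in\cH$ and $A(t)=\operatorname{diag}\dot\ell(t)$. The operator $\partial_t+Ay\cdot\nabla+A$ annihilates $U_{\ell(t)}$ and maps gradients to gradients. Thus $w(t)=w_{\ell(t)}$ is the classical solution of the Euler system linearized at the flow $Ay$:
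\begin{equation}\label{lin}
\partial_tw+Ay\cdot\nabla w+Aw+\nabla\pi=0,\qquad\dv w=0.
\end{equation}

\subsection{Superposition of layers}
We begin with a single layer. It is essential that the constants depend on $u$ only through its Lipschitz norm.

\begin{lem}\label{one}
Let $U$ be a seed and $M>0$. There exist $h_0,C_0>0$, depending only on $U$ and $M$, with the following property. Let $u\in\cE$ satisfy $\|\nabla u\|_{L^\infty([0,2]\times\RR^d)}\le M$, let $\ell=\ell[u]$ and $0<h\le h_0$. For all sufficiently small $\kappa$, the solution $u'$ with initial datum $u(0)+h\kappa(\PP U)(\cdot/\kappa)$ belongs to $\cE$, and
$$
u'(t,x)=u(t,x)+\kappa W(t,x/\kappa),\qquad\sup_{0\le t\le2}\|W(t)-hw_{\ell(t)}\|_{H^d}\le C_0h^2.
$$
\end{lem}
\begin{proof}
The solution $u'$ is symmetric by uniqueness. Set $b(t,y)=\kappa^{-1}u(t,\kappa y)$. As long as $u'$ exists,
$$
\partial_tW+(b+W)\cdot\nabla W+W\cdot\nabla b+\nabla p_1=0,\qquad\dv W=0.
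$$
By \eqref{lin}, the divergence-free field $Z=W-hw$ vanishes at $t=0$ and solves
$$
\partial_tZ+(b+W)\cdot\nabla Z+Z\cdot\nabla(b+hw)+\nabla p_2=-h^2w\cdot\nabla w-hr,
$$
where $r=(b-Ay)\cdot\nabla w+w\cdot\nabla(b-Ay)$. Denote by $C_u$ any constant which may depend on $u$ and $U$, but not on $\kappa\le1$ or $h$. Taylor's formula gives
$$
|b-Ay|\le C_u\kappa|y|^2,\qquad|\nabla(b-Ay)|\le C_u\kappa|y|,\qquad|\nabla^nb|\le C_u\kappa\quad(2\le n\le d+1).
$$
By \eqref{decay}, $r$ and its derivatives up to order $d$ are bounded by $C_u\kappa(1+|y|)^{1-d}$. As $d\geq3$, we get $\|r\|_{H^d}\le C_u\kappa$. For $\kappa$ small we thus have $\|r\|_{H^d}\le h$ and $\|\nabla b\|_{W^{d,\infty}}\lesssim M+1$.

Since $|\ell|\le2M$, the norm $\|w\|_{H^{d+1}}$ is bounded in terms of $U$ and $M$. As $d>\frac d2+1$, the usual energy estimate gives, for $h\le1$,
$$
\frac{d}{dt}\|Z\|_{H^d}\le C(U,M)\Big(\big(1+\|Z\|_{H^d}\big)\|Z\|_{H^d}+h^2\Big).
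$$
For $h\le h_0(U,M)$ a continuity argument yields $\|Z\|_{H^d}\le C_0h^2$. Hence $\nabla u'$ stays bounded, and $u'$ exists and is smooth on $[0,2]$.
\end{proof}

We now add many layers. To a map $G:\ga\to\ga$ we associate the following ordinary differential equation in $\cH$, which we call the \emph{flow of $G$}:
\begin{equation}\label{flow}
\partial_\sigma\dot\ell^\sigma(t)=G\big(\ell^\sigma(t)\big),\qquad t\in[0,2].
\end{equation}

\begin{prop}\label{many}
Let $u\in\cE$, let $U$ be a seed, and let $(\ell^\sigma)_{0\le\sigma\le\bar\sigma}$ solve \eqref{flow} with $G=\cF_U$ and $\ell^0=\ell[u]$. For every $\mu>0$ there exists $u'\in\cE$, which is $\mu$-close to $u$, such that
$$
\|\ell[u']-\ell^{\bar\sigma}\|\le\mu\qquad\textnormal{and}\qquad\|u'(0)-u(0)\|_{\Bo}\le C\bar\sigma\|\PP U\|_{\Bo},
$$
where $C$ depends only on $d$.
\end{prop}
\begin{proof}
Let $\cK\subset\ga$ be the set of points at distance at most $1$ from the range of $(\sigma,t)\mapsto\ell^\sigma(t)$. Put
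$$
B=\sup_{z\in\cK}\|\nabla w_z\|_{L^\infty},\qquad M=\|\nabla u\|_{L^\infty}+B\bar\sigma+1,\qquad h=\bar\sigma/N,
$$
with $N$ large. Starting from $u^{(0)}=u$, we obtain $u^{(n+1)}$ from $u^{(n)}$ by Lemma \ref{one}, with a scale $\kappa_n$. Write $\ell^{(n)}=\ell[u^{(n)}]$. As long as $\|\nabla u^{(n)}\|_{L^\infty}\le M$ and $\ell^{(n)}$ takes its values in $\cK$, the embedding $H^d\hookrightarrow W^{1,\infty}$ gives
$$
\big|\dot\ell^{(n+1)}-\dot\ell^{(n)}-h\cF_U(\ell^{(n)})\big|\le C'h^2,\qquad\|\nabla u^{(n+1)}\|_{L^\infty}\le\|\nabla u^{(n)}\|_{L^\infty}+Bh+C'h^2,
$$
with $C'$ independent of $n$ and $N$. The first inequality is the explicit Euler scheme for \eqref{flow}. By the discrete Gronwall lemma, $\|\ell^{(n)}-\ell^{nh}\|\le C''h$, with $C''$ independent of $n$ and $N$. For $N$ large the two conditions therefore persist up to $n=N$. We set $u'=u^{(N)}$. The estimate of the history follows, and the Besov estimate follows from \eqref{scal}.

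There is $r_0\in\,]0,1[$ such that $U$ and all the $U_z$, $z\in\cK$, are supported in $\{r_0\le|y|\le1/r_0\}$. We choose the scales with $\kappa_{n+1}<r_0^2\kappa_n$. At each time, the vorticities of the $N$ fields $h\kappa_nw_{\ell^{(n)}(t)}(\cdot/\kappa_n)$ then have disjoint supports. Consequently
$$
\|\omega'-\omega\|_{L^\infty}\lesssim Bh+NC'h^2,
$$
which tends to zero as $N\to+\infty$. The $L^2$ estimate and the condition on the initial vorticity hold if the $\kappa_n$ are small enough.
\end{proof}

\subsection{Explicit layers}
For a suitable family of seeds, $\cF_U$ has a fixed direction and a sign.

\begin{lem}\label{expl}
Let $j\ne k$, let $f\in\mathcal C_c^\infty(\{y_jy_k\neq0\})$ be even in each variable, and let $U=f(y)\big(\frac{e_k}{y_k}-\frac{e_j}{y_j}\big)$. Then $U$ is a seed and
$$
\cF_U(z)=\Phi_f(z)(e_j-e_k),\qquad\Phi_f(z):=\frac{2d}{|\mathbb S^{d-1}|}\int_{\RR^d}\frac{f(y)}{|e^zy|^{d+2}}\,dy.
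$$
\end{lem}
\begin{proof}
We have $U_z\cdot\nabla=f(e^{-z}x)\big(x_k^{-1}\partial_k-x_j^{-1}\partial_j\big)$ and
$$
|\mathbb S^{d-1}|\,\partial_m^2\Gamma=|x|^{-d}-d\,x_m^2|x|^{-d-2}.
$$
The operator $x_k^{-1}\partial_k-x_j^{-1}\partial_j$ annihilates radial functions and maps $x_m^2$ to $2(\delta_{mk}-\delta_{mj})$. We conclude by \eqref{FU} and the change of variables $x=e^zy$, whose Jacobian is $1$.
\end{proof}

\begin{lem}\label{plateau}
There exist $c_1,C_1,C_*>0$, depending only on $d$, with the following property. Let $\{i,j,k\}=\{1,2,3\}$ and let $J\subset[-a_*,a_*]$ be a closed interval of length at least $2$. There is a seed $U$ such that
$$
\|\PP U\|_{\Bo}\le C_*e^{C_*a_*},\qquad\cF_U=\Phi^J\,(e_j-e_k),
$$
and such that, for all $z\in\ga$ with $|z_m|\le1$ for $m\ge4$,
\begin{align}
&0\le\Phi^J(z)\le C_1e^{z_i}\min\big\{1,e^{z_j-z_k-\min J}\big\},\label{up}\\
&\Phi^J(z)\ge c_1e^{z_i}\quad\textnormal{if }z_j-z_k\in J\textnormal{ and }z_i\ge0.\label{low}
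\end{align}
\end{lem}
\begin{proof}
Fix $f_0\ge0$ as in Lemma \ref{expl}, equal to $1$ on the set where $1\le|y_j|,|y_k|\le2$ and $|y_m|\le1$ for $m\ne j,k$. Put $s=z_j-z_k$ and $r=\max(e^{z_j},e^{z_k})\approx e^{(|s|-z_i)/2}$. On the support of $f_0$ we have $|e^zy|^2\approx r^2+|\xi|^2$, where $\xi=(e^{z_m}y_m)_{m\ne j,k}\in\RR^{d-2}$. Therefore
$$
\Phi_{f_0}(z)\lesssim e^{-z_i}\int_{\RR^{d-2}}(r^2+|\xi|^2)^{-\frac{d+2}2}d\xi\approx e^{-z_i}r^{-4}\approx e^{z_i-2|s|}.
$$
If $z_i\ge0$ and $|s|\le1$, then $r\lesssim1$, and the range of $\xi$ on the set where $f_0=1$ contains a ball $|\xi|\le cr$. In that case the reverse inequality also holds.

Now let $f_a(y)=f_0(e^{\frac a2(e_j-e_k)}y)$. Then $\Phi_{f_a}(z)=\Phi_{f_0}(z-\frac a2(e_j-e_k))$, so that $s$ is replaced by $s-a$. We take the seed associated with $f=\int_Jf_a\,da$. Integration in $a$ gives \eqref{low} and the bound $\Phi^J(z)\lesssim e^{z_i-2\operatorname{dist}(s,J)}$, which implies \eqref{up}. Finally, $|y|$, $|y_j|^{-1}$ and $|y_k|^{-1}$ are $O(e^{a_*/2})$ on the support of $f$, and the derivatives of $f$ up to order $d+2$ are $O(e^{Ca_*})$. The Besov bound follows from \eqref{leray}.
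\end{proof}

\subsection{Approximation of arbitrary histories}
If no bound is required on the Besov norm, any history can be approximated. This will be used once, to start the induction.

\begin{prop}\label{dense}
Let $\eta>0$. The histories of the solutions $u\in\cE$ such that $\|\omega\|_{L^\infty([0,2]\times\RR^d)}<\eta$ are dense in $\cH$.
\end{prop}
\begin{proof}
Let $\mathcal R$ be the closure of this set of histories. It contains $0$. By Proposition \ref{many} and the continuous dependence for \eqref{flow}, it is invariant under the flow of any $\cF_U$, as long as this flow is defined.

We claim that the $\cF_U$ are dense in $\mathcal C(\cK;\ga)$ for every compact set $\cK\subset\ga$. By linearity and Lemma \ref{expl}, it is enough to show that the closed linear span of the $\Phi_f$ is $\mathcal C(\cK;\RR)$. Letting $f$ concentrate at a point and its reflections, we see that this span contains the functions $(\sum_m\zeta_me^{2z_m})^{-\frac{d+2}2}$ for all $\zeta\in\,]0,+\infty[^d$. It also contains their derivatives in $\zeta$ at $(1,\dots,1)$, which are nonzero multiples of
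$$
S^{-\frac{d+2}2}\prod_m\big(e^{2z_m}/S\big)^{\gamma_m},\qquad S=\sum_me^{2z_m},\quad\gamma\in\NN^d.
$$
The functions $e^{2z_m}/S$ separate the points of $\ga$, so the claim follows from the Stone--Weierstrass theorem.

By Gronwall's lemma, $\mathcal R$ is then invariant under the flow of every bounded Lipschitz map $G$. Freezing $\sigma$ on short intervals, we get the same property for bounded Lipschitz maps $G(\sigma,z)$.

Let $\ell^*\in\cH$ be smooth and choose $a\in\ga$ with $a_1>\|\ell^*\|$. The flow of $G\equiv a$ leads from $0$ to the history $ta$. Next, for $0\le\sigma\le1$, the first component of $\ell^\sigma(t)=ta+\sigma\ell^*(t)$ has a positive time derivative. Hence $\dot\ell^*(t)=G(\sigma,\ell^\sigma(t))$ for a bounded Lipschitz map $G$ depending only on $\sigma$ and $z_1$, and so $ta+\ell^*\in\mathcal R$. The flow of $G\equiv-a$ finally gives $\ell^*\in\mathcal R$.
\end{proof}

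\section{Amplification estimate}\label{s4}

We fix $\varepsilon\in\,]0,10^{-2}[$ such that $20C_*\varepsilon\le1$, and we set
$$
\lambda=1+\varepsilon,\qquad\delta=\frac\varepsilon{20},\qquad D=1+\lambda^2+\lambda^3.
$$
In this section the constants $c,C$, and those implied by $O(\cdot)$, depend only on $d$ and $\varepsilon$. The parameter $L$ is large in terms of them, and $\rho=L^{2/3}$. We introduce two points of $\ga$,
$$
P=(1+\lambda^2,-\lambda^2,-1,0,\dots,0),\qquad Q=(-\lambda^3,1+\lambda^3,-1,0,\dots,0)=P+D(e_2-e_1).
$$
The deformations $e^{LP}$ and $e^{LQ}$ create tubes along the first and the second axis respectively. We consider histories which pass near $LP$ and then follow the segment from $LP$ to $LQ$.

\begin{defi}\label{adm}
A history $\ell\in\cH$ is \emph{$L$-admissible} if there exist times $0<t_1<t_2<t_3<1$ and a number $v\in[1,e^{L^{1/3}}]$ such that:
\begin{enumerate}
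\item[(A0)] $|\ell_m|<1$ on $[0,2]$ for $m\geq4$, and $\ell_m\le(1+\lambda^3+\delta)L$ on $[0,1]$ for $m\le3$.
\item[(A1)] For each $t\le t_1$, either $\ell_1(t)\le(1+\lambda^2-\delta)L$ or $\ell_2(t)\ge(\delta-\lambda^2)L$.
\item[(A2)] $|\ell-LP|\le2\delta L$ on $[t_1,t_2]$.
\item[(A3)] On $[t_2,1]$ we have $|\dot\ell|\le v$ and $|\ell-LP-\nu\,(e_2-e_1)|\le L^{2/3}$, where $\nu$ is a continuous nondecreasing function with $0\le\nu(t_2)\le1$ and $\nu(1)=DL$.
\item[(A4)] $|\ell(1)-LQ|\le\sqrt L$. Moreover $\ell_2(t)\le\ell_2(t_3)=\ell_2(1)-\sqrt L$ for $t\le t_3$, and $\dot\ell_2\ge vL^{-1/8}$ on $[t_3,1]$.
\end{enumerate}
\end{defi}

Let $\Pi z=(z_3,z_1,z_2,z_4,\dots,z_d)$. The following theorem is the core of the construction.

\begin{thm}\label{th2}
There exists $L_0$ with the following property. Let $L\geq L_0$ and let $u\in\cE$ have an $L$-admissible history. For every $\mu>0$ there exists $u'\in\cE$, which is $\mu$-close to $u$, such that $\Pi\,\ell[u']$ is $\lambda L$-admissible and
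$$
\|u'(0)-u(0)\|_{\Bo}\le2e^{-L}.
$$
\end{thm}

We shall apply the next lemma twice. It says that when a history forms tubes along the axis $i$, its later part can be translated cheaply, by an amount of order $L$, in the direction $e_j-e_k$.

\begin{lem}\label{kick}
Let $\{i,j,k\}=\{1,2,3\}$, $|s_*|\le4\varepsilon L$ and $K\in[L,4L]$, and set
$$
\cW(z)=e^{z_i}\min\big\{1,e^{z_j-z_k-s_*+\delta L}\big\}.
$$
Let $u\in\cE$ have a history $\ell$ with $|\ell_m|<1$ on $[0,2]$ for $m\ge4$, and put $s=\ell_j-\ell_k$. Let $I\subset[\alpha,\beta]\subset[0,1]$ be intervals such that $\theta:=\int_Ie^{\ell_i}dt\ge e^{3L/2}$ and
\begin{enumerate}
\item[(K1)] $\ell_i\ge0$ and $|s-s_*|\le5\delta L$ on $[\alpha,\beta]$, and $s\ge s_*-\delta L$ on $I$;
\item[(K2)] $\cW(\ell(t))\le\theta L^{-2}$ for $t\in[0,\alpha]$.
\end{enumerate}
Then there exists $\phi\in\mathcal C^1([0,2])$, with $\phi(0)=0$ and $\phi(1)=K$, such that:
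\begin{enumerate}
\item[(a)] $0\le\dot\phi\le CL\theta^{-1}\,\cW\big(\ell+\phi\,(e_j-e_k)\big)$ on $[0,2]$, and $\dot\phi\le C/L$ on $[0,\alpha]$.
\item[(b)] If $\int_0^1e^{\ell_i}dt\le2\theta$, then $\dot\phi\ge cL\theta^{-1}e^{\ell_i}$ on $I$.
\item[(c)] For every $\mu>0$ there is $u'\in\cE$, which is $\mu$-close to $u$, with
$$
\|\ell[u']-\ell-\phi\,(e_j-e_k)\|\le\mu,\qquad\|u'(0)-u(0)\|_{\Bo}\le e^{-L}.
$$
\end{enumerate}
\end{lem}
\begin{proof}
We use the seed of Lemma \ref{plateau} with $J=[s_*-\delta L,s_*+15\delta L]\subset[-5\varepsilon L,5\varepsilon L]$. The flow issued from $\ell$ has the form $\ell^\sigma=\ell+\phi^\sigma(e_j-e_k)$, with
$$
\dot\phi^\sigma(t)=\int_0^\sigma\Phi^J\big(\ell^{\sigma'}(t)\big)d\sigma',\qquad\phi^\sigma(0)=0.
$$
It leaves $\ell_i$ unchanged and replaces $s$ by $s+2\phi^\sigma$. The function $\phi^\sigma(t)$ is nondecreasing in $t$ and in $\sigma$, and $\cW$ is nondecreasing in the direction $e_j-e_k$. So \eqref{up} gives
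\begin{equation}\label{phiup}
0\le\dot\phi^\sigma\le C_1\sigma\,\cW(\ell^\sigma)\le C_1\sigma e^{\ell_i}.
\end{equation}
In particular the flow exists for all $\sigma\geq0$. We define
$$
\sigma_0=\frac{5\delta L}{c_1\theta},\qquad\sigma_1=\sigma_0\exp\Big(\frac{2C_1}{c_1\delta}\Big)\le\frac{CL}\theta\cdot
$$

Let $\sigma\le\sigma_1$. As long as $\phi^\sigma(\alpha)\le1$, we have $\cW(\ell^\sigma)\le e^2\cW(\ell)$ on $[0,\alpha]$. Then (K2) and \eqref{phiup} yield
\begin{equation}\label{early}
\dot\phi^\sigma\le C/L\quad\textnormal{on }[0,\alpha].
\end{equation}
By continuity in $\sigma$, both bounds hold for all $\sigma\le\sigma_1$ when $L$ is large.

We now bound $\phi^\sigma(\beta)$ from below, using $\partial_\sigma\phi^\sigma(\beta)=\int_0^\beta\Phi^J(\ell^\sigma)dt$. As long as $\phi^\sigma(\beta)\le5\delta L$, (K1) gives $s+2\phi^\sigma\in J$ on $I$, so that $\partial_\sigma\phi^\sigma(\beta)\ge c_1\theta$ by \eqref{low}. Hence $\phi^{\sigma_0}(\beta)\ge5\delta L$.

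For $\sigma\in[\sigma_0,\sigma_1]$ there is therefore an interval $I_\sigma\subset[\alpha,\beta]$ on which $\phi^\sigma$ rises from $3\delta L$ to $5\delta L$. On this interval $s+2\phi^\sigma\in J$. Using \eqref{low} and then \eqref{phiup}, we get
$$
\partial_\sigma\phi^\sigma(\beta)\ge c_1\int_{I_\sigma}e^{\ell_i}dt\ge\frac{c_1}{C_1\sigma}\int_{I_\sigma}\dot\phi^\sigma dt=\frac{2c_1\delta L}{C_1\sigma}\cdot
$$
Integration from $\sigma_0$ to $\sigma_1$ gives $\phi^{\sigma_1}(1)\ge\phi^{\sigma_1}(\beta)\ge4L$. Thus $\phi^{\bar\sigma}(1)=K$ for some $\bar\sigma\le\sigma_1$, and we take $\phi=\phi^{\bar\sigma}$. Part (a) follows from \eqref{phiup} and \eqref{early}.

For (b), let $\sigma\le\sigma_2:=2\delta L/(C_1\theta)$. By \eqref{phiup} we have $\phi^\sigma(1)\le4\delta L<K$. Hence $\bar\sigma>\sigma_2$, and $s+2\phi^\sigma\in J$ on $I$ for these values of $\sigma$. By \eqref{low}, $\dot\phi\ge c_1\sigma_2e^{\ell_i}$ on $I$.

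Part (c) follows from Proposition \ref{many}, since
$$
\bar\sigma\|\PP U\|_{\Bo}\le CLe^{-3L/2}e^{5C_*\varepsilon L}\le CLe^{-5L/4}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\ell=\ell[u]$ and $L'=\lambda L$. By (A3) and (A4) we have $\sqrt L/v\le1-t_3\le L^{5/8}/v$. Therefore
\begin{equation}\label{end}
|\ell-\ell(1)|\le L^{5/8}\quad\textnormal{and}\quad|\ell-LQ|\le2L^{5/8}\quad\textnormal{on }[t_3,1].
\end{equation}
In particular $\nu(t_3)\ge DL-2\rho$. So we can choose $t_2<\tau_1<\tau_2<t_3$ such that
$$
\nu(\tau_1)=\delta L,\qquad\nu(\tau_2)=DL-\tfrac32\delta L'.
$$
Since $|\ell(\tau_1)-\ell(t_2)|>1$, we have $t_2+1/v<\tau_1$.

\medskip
\emph{Step 1: using the tubes along the second axis.}
We apply Lemma \ref{kick} with
$$
(i,j,k)=(2,1,3),\quad s_*=(1-\lambda^3)L,\quad K=DL',\quad I=[\alpha,\beta]=[t_3,1].
$$
Condition (K1) follows from \eqref{end}. Put $H=\ell_2(1)\ge2L$. The bounds $vL^{-1/8}\le\dot\ell_2\le v$ on $I$ give
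$$
e^{H-1}/v\le\theta\le L^{1/8}e^H/v.
$$
Since $v\le e^{L^{1/3}}$, we get $\theta\geq e^{3L/2}$. By (A4), we also get $e^{\ell_2}\le e^{H-\sqrt L}\le\theta L^{-2}$ on $[0,t_3]$. This proves (K2) and the assumption of part (b). Let $\phi$ be the resulting function and set
$$
\Theta=Le^H/\theta\in[L^{7/8}v,\ eLv].
$$
Then $\phi$ is nondecreasing, $\phi(1)=DL'$, and
\begin{equation}\label{phi}
\dot\phi\le C/L\ \textnormal{ on }[0,t_3],\qquad\dot\phi\le C\Theta\ \textnormal{ on }[t_3,1],\qquad\dot\phi\ge c\Theta\ \textnormal{ on }[1-1/v,1].
\end{equation}
Part (c) gives a solution $\tilde u$, which is $\frac\mu2$-close to $u$, with history
$$
\tilde\ell=\ell+\phi\,(e_1-e_3)+O(1/L)\quad\textnormal{in }\cH.
$$
We take the error in (c) so small that $|\tilde\ell_m|<1$ on $[0,2]$ for $m\geq4$.

\medskip
\emph{Step 2: using the tubes along the first axis.}
We apply Lemma \ref{kick} to $\tilde u$, with
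$$
(i,j,k)=(1,3,2),\quad s_*=(\lambda^2-1)L,\quad K=K_2:=(1+\lambda+\lambda^3)L,
$$
and with $\alpha=t_1$, $\beta=t_2+1/v$, $I=[t_2,\beta]$. Note that $\tilde\ell=\ell+O(1/L)$ on $[0,t_3]$. By (A3), $|\tilde\ell-LP|\le2\rho$ on $I$. Together with (A2), this proves (K1), and the new value of $\theta$ satisfies
$$
\theta\ge e^{(1+\lambda^2)L-3\rho}.
$$
For the points $z$ under consideration we have $z_1+z_3-z_2=-2z_2+O(1)$, so that
$$
\cW(z)\le C\min\big\{e^{z_1},\,e^{-2z_2+(1-\lambda^2+\delta)L}\big\}.
$$
It follows that
\begin{equation}\label{inactive}
\cW(z)\le\theta L^{-2}\quad\textnormal{whenever}\quad z_1\le(1+\lambda^2-\delta)L+2\rho\quad\textnormal{or}\quad z_2\ge(\delta-\lambda^2)L-\rho.
\end{equation}
Thus (A1) implies (K2). Let $\psi$ be the function given by the lemma.

We must check that the new layers have a negligible effect after the time $\tau_1$, although they see the part of the history created in Step 1. Let $z=\tilde\ell(t)+\psi(t)(e_3-e_2)$. If $t\in[\tau_1,t_3]$, then $z_1\le(1+\lambda^2-\delta)L+2\rho$ by (A3). If $t\in[t_3,1]$, then \eqref{end} and $\psi(t)\le K_2$ give
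$$
z_2\ge(1+\lambda^3)L-\rho-K_2=-\lambda L-\rho\ge(\delta-\lambda^2)L-\rho.
$$
In both cases \eqref{inactive} applies. By part (a),
\begin{equation}\label{psi}
0\le\dot\psi\le C/L\quad\textnormal{on }[0,t_1]\cup[\tau_1,1].
\end{equation}
Part (c) gives a solution $u'$ which is $\frac\mu2$-close to $\tilde u$. It is $\mu$-close to $u$ and satisfies the required Besov bound. Its history is
$$
\ell'=\ell+\phi\,(e_1-e_3)+\psi\,(e_3-e_2)+O(1/L)\quad\textnormal{in }\cH,
$$
and we can again ensure that $|\ell'_m|<1$ on $[0,2]$ for $m\ge4$.

\medskip
\emph{Step 3: the new history is admissible.}
Let $\bar\ell=\Pi\ell'$. The points $P$ and $Q$ were chosen so that
$$
\Pi\big(LQ+K_2(e_3-e_2)\big)=L'P,\qquad\textnormal{while}\qquad\Pi(e_1-e_3)=e_2-e_1.
$$
By \eqref{psi} and $\psi(1)=K_2$, we obtain
\begin{equation}\label{new}
\bar\ell=L'P+\Pi(\ell-LQ)+\phi\,(e_2-e_1)+O(1/L)\quad\textnormal{in }\mathcal C^1([\tau_1,1]).
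\end{equation}
We check Definition \ref{adm} for $\bar\ell$ and $L'$, with
$$
t_1'=\tau_2,\qquad t_2'=t_3,\qquad\nu'=\phi,\qquad v'=C_2\Theta,
$$
where $C_2$ is a large constant. The time $t'_3$ is chosen below. We have $1\le v'\le CLe^{L^{1/3}}\le e^{(L')^{1/3}}$ for $L$ large.

\smallskip
(A3) On $[t_3,1]$, \eqref{new} and \eqref{phi} give $|\dot{\bar\ell}|\le v+C\Theta+1\le v'$. By \eqref{end},
$$
|\bar\ell-L'P-\phi\,(e_2-e_1)|\le2L^{5/8}+1\le(L')^{2/3}.
$$
Moreover $\phi(t_3)\le1$ and $\phi(1)=DL'$.

\smallskip
(A2) On $[\tau_2,t_3]$ we have $|\ell-LQ|\le\frac32\delta L'+\rho$ and $\phi=O(1/L)$. So \eqref{new} gives $|\bar\ell-L'P|\le2\delta L'$.

\smallskip
(A1) For $t\le t_1$, the old condition (A0) and the inequality $\varepsilon>(1+\lambda)\delta$ give
$$
\bar\ell_1=\ell_3+O(1/L)\le(1+\lambda^3+\delta)L+1\le(1+\lambda^2-\delta)L'.
$$
For $t_1\le t\le\tau_2$, the old conditions (A2) and (A3) give
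$$
\bar\ell_2=\ell_1+O(1/L)\ge-\lambda^3L+\tfrac32\delta L'-\rho-1\ge(\delta-\lambda^2)L'.
$$

\smallskip
(A0) The components $\ell'_1$ and $\ell'_2$ on $[0,t_3]$, and $\ell'_3$ on $[0,t_1]$, are at most $(1+\lambda^3+\delta)L+1$. On $[t_1,t_3]$ we have
$$
\ell_3'\le(2\delta-1)L+K_2+1=(\lambda+\lambda^3+2\delta)L+1.
$$
Both quantities are smaller than $(1+\lambda^3)L'$. On $[t_3,1]$ the required bound follows from the new condition (A3).

\smallskip
(A4) By \eqref{new}, $|\bar\ell(1)-L'Q|\le\sqrt L+1\le\sqrt{L'}$. On $[1-1/v,1]$, \eqref{phi} and $\Theta\ge L^{7/8}v$ give
$$
\dot{\bar\ell}_2\ge c\Theta-v-1\ge\tfrac c2\Theta\ge v'(L')^{-1/8}.
$$
So $\bar\ell_2$ increases by at least $\frac c2L^{7/8}$ on this interval. We define $t_3'\in\,]1-1/v,1[$ by $\bar\ell_2(t_3')=\bar\ell_2(1)-\sqrt{L'}$. It remains to prove that $\bar\ell_2(t)\le\bar\ell_2(1)-\sqrt{L'}$ for $t\le1-1/v$. If $t\ge t_3$, then $\phi(1)-\phi(t)\ge cL^{7/8}$, and \eqref{end} and \eqref{new} yield
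$$
\bar\ell_2(t)\le\bar\ell_2(1)+L^{5/8}+1-cL^{7/8}.
$$
If $t\le t_3$, then
$$
\bar\ell_2(t)=\ell'_1(t)\le(1+\lambda^3+\delta)L+1\le(1+\lambda^3)L'-2\sqrt{L'}.
$$
Both bounds are sufficient for $L$ large, and Theorem \ref{th2} is proved.
\end{proof}

\section{Proofs of the main results}\label{s5}

\subsection{General statement}
Theorem \ref{th1} will be deduced from a statement about smooth solutions. It shows in particular that $\|\nabla u\|_{L^1_TL^\infty}$ admits no a priori bound in terms of $T$, $\|u_0\|_{\Bo}$ and $\|\omega\|_{L^\infty_TL^\infty}$.

\begin{thm}\label{th3}
Let $d\ge3$ and $\eta>0$. There exists a sequence $(u^n)_{n\geq0}$ in $\cE$ such that $\|\omega^0\|_{L^\infty([0,2]\times\RR^d)}<\eta/2$, each $u^{n+1}$ is $2^{-n-2}\eta$-close to $u^n$, and
$$
\sum_{n\ge0}\|u^{n+1}(0)-u^n(0)\|_{\Bo}<+\infty,\qquad\lim_{n\to+\infty}\int_0^1|\nabla u^n(t,0)|\,dt=+\infty.
$$
\end{thm}

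In the opposite direction, a fast enough profile restores the criterion.

\begin{thm}\label{th4}
Let $\Psi$ be a profile such that $\sum_{q\ge1}\frac1q\log\frac{\Psi(q)}{\Psi(q-1)}=+\infty$. Then \eqref{bkm} holds for every divergence-free $u_0\in\BP$.
\end{thm}

We first explain how Theorem \ref{th3} implies Theorem \ref{th1}.

\subsection{Proof of Theorem \ref{th1}}
The data $u^n(0)$ converge in $\Bo$ to a divergence-free field $u_0$. Outside any ball centered at the origin, the vorticities $\omega^n(0)$ are eventually independent of $n$. So the vorticity of $u_0$ is compactly supported and smooth outside the origin. The sequence $(u^n)$ converges in $\mathcal C([0,2];L^2)$ to a weak solution $u^\infty$ of \eqref{E}, and $(\omega^n)$ converges uniformly. The vorticity of $u^\infty$ is thus continuous and bounded by $\eta$.

Let $u\in\mathcal C([0,T^*[;\Bc)$ be the maximal solution with datum $u_0$. The $L^2$ estimate for the difference of two solutions gives
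\begin{equation}\label{L2}
\|u^n(t)-u(t)\|_{L^2}\le\|u^n(0)-u_0\|_{L^2}\,e^{CV(t)},\qquad t<\min(T^*,2).
\end{equation}
Therefore $u=u^\infty$ on this interval. By the local theory, it only remains to show that $T^*\le1$.

Assume that $T^*>1$, so that $V(1)$ is finite. The increments of $(u^n(0))$ are summable in $\Bc$, and hence
$$
\sum_q2^{q(\frac d2+1)}\sup_n\|\Delta_qu^n(0)\|_{L^2}<+\infty.
$$
By Lemma \ref{prof} there is a profile $\Psi$ such that $u_0$ and all the $u^n(0)$ are bounded in $\BP$ by a constant $M_0$. Set $V_n(t)=\int_0^t\|\nabla u^n\|_{L^\infty}d\tau$, and let $t\le1$ be such that $V_n(t)\le V(1)+1$. We cut the frequencies at a level $N$. Bernstein inequalities, \eqref{L2} and Lemma \ref{ener} give
$$
\|\nabla(u^n-u)(t)\|_{L^\infty}\le Ce^{C(V(1)+1)}\Big(2^{N(\frac d2+1)}\|u^n(0)-u_0\|_{L^2}+\frac{M_0}{\Psi(N)}\Big).
$$
Choosing first $N$ and then $n$ large, we make the right-hand side smaller than $\frac12$. By continuity, $V_n(1)\le V(1)+\frac12$ for all large $n$. This contradicts Theorem \ref{th3}. \qed

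\subsection{Construction of the smooth solutions}
We prove Theorem \ref{th3}. Fix $L\ge L_0$ large. Consider the continuous path which is affine on $[0,\frac12]$ and on $[\frac12,2]$, and takes the values $0$, $LP$, $LQ$ at the times $0$, $\frac12$, $1$. By mollifying it near $t=\frac12$ we get $\ell^*\in\cH$, which differs from it by at most $1$ and satisfies $\|\ell^*\|\le2DL$.

Every $\ell\in\cH$ with $\|\ell-\ell^*\|\le\frac14$ is $L$-admissible. Indeed, one can take
$$
t_1=\frac12-\frac{3\delta}{4(1+\lambda^2)},\qquad t_2=\frac12,\qquad\nu(t)=(2t-1)DL,\qquad v=7L,
$$
and define $t_3$ by $\ell_2(t_3)=\ell_2(1)-\sqrt L$. By Proposition \ref{dense}, there is $u^0\in\cE$ with an $L$-admissible history and with $\|\omega^0\|_{L^\infty}<\eta/2$.

The system \eqref{E}, the class $\cE$ and the norms we use are invariant under permutations of the coordinates. We can therefore apply Theorem \ref{th2} repeatedly, with $\mu=2^{-n-2}\eta$ at step $n$. We obtain solutions $u^n\in\cE$ such that $\Pi^n\ell[u^n]$ is $\lambda^nL$-admissible and
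$$
\|u^{n+1}(0)-u^n(0)\|_{\Bo}\le2e^{-\lambda^nL}.
$$
These bounds are summable. Finally, (A4) gives
$$
\int_0^1|\nabla u^n(t,0)|\,dt\ge\big|\ell[u^n](1)\big|\ge\lambda^nL,
$$
which tends to infinity. \qed

\subsection{The criterion for fast profiles}
We prove Theorem \ref{th4}. Assume that $T^*$ is finite, so that $V(t)\to+\infty$ as $t\to T^*$. Let $C$ be the constant of Lemma \ref{ener}, and denote by $C_0$ any constant depending on $u_0$ and $\Psi$. We have $\|\Delta_q\nabla u\|_{L^\infty}\lesssim\|\omega\|_{L^\infty}$ for $q\geq0$. With the conservation of energy and Lemma \ref{ener}, this gives, for every $N\ge1$,
$$
\|\nabla u(t)\|_{L^\infty}\le C_0\Big(1+N\|\omega(t)\|_{L^\infty}+\frac{e^{CV(t)}}{\Psi(N)}\Big).
$$
For $N$ large, let $T_N<T^*$ be the first time at which $CV=\log\Psi(N)$. Integrating over $[T_{N-1},T_N]$, we get
$$
\frac1N\log\frac{\Psi(N)}{\Psi(N-1)}\le C_0\int_{T_{N-1}}^{T_N}\big(1+\|\omega(t)\|_{L^\infty}\big)dt.
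$$
Summation over $N$ shows that $\int_0^{T^*}\|\omega(t)\|_{L^\infty}dt=+\infty$. \qed

\begin{thebibliography}{99}

\bibitem{AHK} H. Abidi, T. Hmidi and S. Keraani, \emph{On the global well-posedness for the axisymmetric Euler equations}, Math. Ann. 347 (2010).

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BC1} J. Bang and A. Cheskidov, \emph{Sharp ill-posedness of the Euler equations in Lorentz spaces}, arXiv:2605.16502.

\bibitem{BC2} J. Bang and A. Cheskidov, \emph{Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data}, arXiv:2611.18151.

\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984), 61--66.

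\bibitem{BL} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).

\bibitem{Chae} D. Chae, \emph{Local existence and blow-up criterion for the Euler equations in the Besov spaces}, Asymptot. Anal. 38 (2004), 339--358.

\bibitem{Chen} J. Chen, \emph{Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity II}, arXiv:2605.15130.

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\RR^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE 11 (2025), 19.

\bibitem{El} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\RR^3$}, Ann. of Math. 194 (2021).

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{Ill-posedness for the incompressible Euler equations in critical Sobolev spaces}, Ann. PDE 3 (2017).

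\bibitem{EM} T. M. Elgindi and N. Masmoudi, \emph{Ill-posedness results in critical spaces for some equations arising in hydrodynamics}, arXiv:1405.2478.

\bibitem{H} T. Hmidi, \emph{Low Mach number limit for the isentropic Euler system with axisymmetric initial data}, J. Inst. Math. Jussieu 12 (2013).

\bibitem{HK} T. Hmidi and S. Keraani, \emph{Incompressible viscous flows in borderline Besov spaces}, Arch. Ration. Mech. Anal. 189 (2008).

\bibitem{HS} T. Hmidi and S. Sulaiman, \emph{Incompressible limit for the two-dimensional isentropic Euler system with critical initial data}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014). The numbering of statements refers to the 2012 arXiv version.

\bibitem{KJ} J. Kim and I.-J. Jeong, \emph{A simple ill-posedness proof for incompressible Euler equations in critical Sobolev spaces}, J. Funct. Anal. 283 (2022).

\bibitem{KOT} H. Kozono, T. Ogawa and Y. Taniuchi, \emph{The critical Sobolev inequalities in Besov spaces and regularity criterion to some semi-linear evolution equations}, Math. Z. 242 (2002).

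\bibitem{OAI} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint, 2026.

\bibitem{PP} H. C. Pak and Y. J. Park, \emph{Existence of solution for the Euler equations in a critical Besov space $B^1_{\infty,1}(\RR^n)$}, Comm. Partial Differential Equations 29 (2004).

\bibitem{Sh} S. Shkoller, \emph{Incompressible Euler blowup below the $C^{1,\frac13}$ threshold}, arXiv:2603.10945.

\bibitem{V} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. 145 (1998).

\bibitem{Z} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.

\end{thebibliography}
\end{document}
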